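\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\SH}{\mathbf H}
\newcommand{\Is}{I^\#}
\newcommand{\Ms}{\mathit{HM}^\#}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{Instanton and monopole cobordism maps of homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that framed instanton homology and its monopole counterpart are isomorphic as projective functors on the category of integer homology spheres and cobordisms with trivial first homology. That is, a single isomorphism for each homology sphere intertwines every cobordism map, in every basic class, up to a nonzero scalar. In particular, the two projective actions of the mapping class group agree. We deduce this from the equality of dimensions recently proved by Baldwin, Li, Sivek and Ye, using bypass triangles and invariant theory.
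\end{abstract}
\maketitle

\section{Introduction}

The instanton and Seiberg--Witten equations each assign Floer groups to 3-manifolds and linear maps to cobordisms. Since the work of Witten \cite{Wit}, it has been expected that the two theories carry the same information over $\C$. For the groups, this was made precise by Kronheimer and Mrowka \cite[Conjecture 7.24]{KM2}, who predicted that the sutured instanton, monopole and Heegaard Floer homologies coincide.

Alfieri, Baldwin, Dai and Sivek \cite{ABDS} confirmed the prediction for boundaries of almost-rational plumbings. Their isomorphism has a four-dimensional origin. In even degree, both Floer groups are spanned by the invariants of the plumbed 4-manifold, one for each characteristic vector, and these invariants satisfy the same relations up to sign. Very recently, Baldwin, Li, Sivek and Ye \cite{BLSY1,BLSY2} proved that the groups are isomorphic for all balanced sutured manifolds with $H_2=0$, and hence for all rational homology spheres.

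An isomorphism of groups does not by itself compare the cobordism maps, which are what give Floer theory access to 4-manifolds. In this paper we compare them. We show that, for integer homology spheres, the isomorphisms can be chosen to respect all cobordisms at once. We never compare the two sets of equations. Instead, we show that the dimensions of the sutured groups determine the cobordism maps, up to rescaling and a simultaneous change of basis.

\subsection{Statement of results}
All closed 3-manifolds below are connected, oriented and equipped with an embedded ball. All cobordisms are smooth, connected, oriented and equipped with a framed arc joining the balls. A \emph{homology sphere} is an integer homology sphere. We write $\Is(Y)$ for framed instanton homology. We write $\Ms(Y)$ for its monopole counterpart, the sutured monopole homology of $Y$ minus a ball. Both have complex coefficients, and $\Ms(Y)\cong\widehat{\mathit{HF}}(Y;\C)$.

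If $b_1(W)=0$, then the map induced by a cobordism $W$ is a sum of components indexed by homomorphisms $k:H_2(W)\to\Z$. The monopole components $\Ms(W;k)$ come from spin$^c$ structures. The instanton components $\Is(W;k)$ were constructed by Baldwin and Sivek \cite{BS5}. We write $f\doteq g$ if $f=cg$ for some $c\in\C^\times$.

\begin{theorem}\label{thm:main}
There are isomorphisms of $\Z/2\Z$-graded vector spaces
\[\Phi_Y:\Is(Y)\to\Ms(Y),\]
one for each homology sphere $Y$, with the following property. For every cobordism $W:Y_0\to Y_1$ between homology spheres with $H_1(W;\Z)=0$, and every $k:H_2(W)\to\Z$,
\[\Phi_{Y_1}\circ\Is(W;k)\doteq\Ms(W;k)\circ\Phi_{Y_0}.\]
\end{theorem}

There is no restriction on $b^+(W)$ or on the handles of $W$. The same $\Phi_Y$ is used wherever $Y$ occurs, including at both ends of one cobordism.

\begin{corollary}\label{cor:rank}
For $W$ and $k$ as above, $\Is(W;k)$ and $\Ms(W;k)$ have the same rank. If $Y_0=Y_1$, then they have the same Jordan form after rescaling.
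\end{corollary}

\begin{corollary}\label{cor:mcg}
Let $Y$ be a homology sphere. The projective representations of its mapping class group, relative to a ball, on $\Is(Y)$ and on $\Ms(Y)$ are isomorphic.
\end{corollary}

The Seiberg--Witten dimension formula now constrains the instanton maps as well:

\begin{corollary}\label{cor:nil}
Let $W$ be a cobordism from a homology sphere to itself with $H_1(W;\Z)=0$. Then $\Is(W;k)$ is nilpotent unless $k^2=2\chi(W)+3\sigma(W)$.
\end{corollary}

The geometric part of the proof is a statement about dimensions. Fix a class of maps defined in both theories. A \emph{constructible subspace} is one obtained from zero subspaces and whole Floer groups by finitely many sums, intersections, images and preimages under these maps. We regard it as a recipe which can be followed in either theory.

\begin{theorem}\label{thm:dim}
Every subspace constructible from the maps in Theorem~\ref{thm:main} has the same dimension in the instanton and monopole theories.
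\end{theorem}

We note three limitations. We do not compute the scalars in Theorem~\ref{thm:main}, and they may depend on $k$. We do not treat general rational homology spheres. Finally, we compare with monopole rather than Heegaard Floer maps, because functoriality of the latter over $\Z$ is still in preparation \cite{AM}.

\subsection{Organization}
Section~\ref{sec:background} collects the properties shared by the two theories. Section~\ref{sec:bypass} proves the analogue of Theorem~\ref{thm:dim} for bypass maps, by turning a composite of bypass maps into a single one on a larger handlebody. Section~\ref{sec:cob} expresses cobordism maps through bypass maps and proves Theorem~\ref{thm:dim}. The method used there, of finding the homology of a closed manifold inside that of a handlebody with highly twisted sutures, comes from \cite{LY1,BLY}. Section~\ref{sec:iso} proves Theorem~\ref{thm:main}, and Section~\ref{sec:app} proves the corollaries.

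\section{Background}\label{sec:background}

\subsection{Sutured homology}
Let $\SH(M,\gamma)$ denote either $\mathit{SHI}(-M,-\gamma)$ or $\mathit{SHM}(-M,-\gamma)$, over $\C$. Each is the extremal summand, with respect to a distinguished surface, of the Floer homology of a closure \cite{KM2}. Each is natural up to scalars \cite{BS1}. We suppress the orientation reversal from now on, and use the following properties.

\begin{enumerate}
\item[(S1)] Contact handle attachments and surgeries in the interior induce maps. Maps with disjoint supports commute up to scalars, and 1-handle maps are isomorphisms. Up to a scalar, a composite of handle maps depends only on the attached contact structure. In particular, a trivial bypass induces the map given by isotopy of the sutures \cite{BS2,BS3,Li1}.

\item[(S2)] The three maps of a bypass triple form an exact triangle \cite{BS2,BS4}.

\item[(S3)] If $M$ is a handlebody and $(M,\gamma)$ is not taut, then $\SH(M,\gamma)=0$ \cite{KM2,LY2}. In positive genus, this applies if $\gamma$ has a contractible component or misses a nonseparating disk.

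\item[(S4)] $\SH(M,\gamma)$ is graded by an affine space over $H_1(M)/\text{torsion}$ \cite{Li2,GL,LY2}. A class $\phi\in H^1(M)$ is dual to a surface which extends to a closed surface $\bar S$ in a suitable closure. Up to an additive constant, the $\phi$-degree is half the eigenvalue of $\mu(\bar S)$, or half of $\langle c_1,\bar S\rangle$. Bypass maps are homogeneous, and handle maps preserve the grading of a surface disjoint from the attaching region.

On a handlebody, we normalize the grading using a complete system of disks. An isotopy of the sutures then shifts it by the same amount in both theories. If each disk meets $\gamma$ at most twice, the group lies in degree zero.

\item[(S5)] Let $s\subset\partial M$ be a curve meeting $\gamma$ twice, with $\phi(s)=q>0$ for some $\phi\in H^1(M)$. Let $M[s]$ be the result of attaching a contact 2-handle along $s$. Let $V_n$ be the homology of $M$ with its sutures twisted $n$ times along $s$. With the appropriate sign for the twist, there are bypass maps $x,y:V_n\to V_{n+1}$ and an exact triangle
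\[\cdots\to V_n\to V_{n+1}\xrightarrow{\ \beta\ }\SH(M[s])\xrightarrow{\ \alpha\ }V_n\to\cdots.\]
Here $\beta$ is the 2-handle map, induced by surface-framed surgery on a push-off of $s$, and $\alpha$ is induced by the surgery which undoes that one. They satisfy
\[\beta x\doteq\beta y\doteq\beta,\qquad x\alpha\doteq y\alpha\doteq\alpha.\]
Normalize the gradings so that $x$ and $y$ have degrees $[s]/2$ and $-[s]/2$. There is a constant $C$ such that $V_n$ vanishes in $\phi$-degrees $|j|>q|n|/2+C$. Moreover, $x$ is an isomorphism except within $C$ of $j=-qn/2$, and $y$ is an isomorphism except within $C$ of $j=qn/2$. See \cite[Section 3]{LY1}.

The constant comes from the adjunction inequality for a surface dual to $\phi$. It is therefore unaffected by twisting along other curves, disjoint from $s$ and from each other, on which $\phi$ vanishes.
\end{enumerate}

\begin{remark}
Some of these references treat monopoles in characteristic two. They do so in order to use the surgery triangle; compare the axiomatic account in \cite{LY2}. That triangle is now known over $\Q$ \cite{LRS} and over $\Z$ \cite{QY}, with signs on the spin$^c$ summands of its maps.

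The signs are harmless. We need exactness for the unsigned maps at each term of (S2), and at $\SH(M[s])$ in (S5). At such a term the surgery curve crosses a product disk once, so in a suitable closure it crosses a torus once. Only spin$^c$ structures whose $c_1$ vanishes on this torus contribute. Each of the two adjacent maps therefore sends distinct summands to distinct summands, through a single spin$^c$ structure on the cobordism. So the signs change neither its kernel nor its image.
\end{remark}

Our only input relating the two theories is the following.

\begin{theorem}\label{thm:input}
If $(M,\gamma)$ is a balanced sutured handlebody, then $\dim\SH(M,\gamma)$ is the same in both theories.
\end{theorem}

Indeed, both dimensions equal $\dim\mathit{SFH}(M,\gamma;\C)$. For instantons this is \cite{BLSY2}. For monopoles it follows from the integral isomorphism of Kutluhan--Lee--Taubes \cite{KLT} and the identification of the extremal part of $\mathit{HF}^+$ of a closure with $\mathit{SFH}$. For that identification see \cite{Lek}; over $\Z$, it is given by the argument of \cite[Corollary 4.5]{OS} together with \cite{Juh}.

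\subsection{Cobordism maps}\label{sec:cobbackground}
Write $H(Y)$ for $\SH$ of the complement of the ball in $Y$, with one suture. It can be computed from the closure $Y\#(\Sigma\times S^1)$, for any surface $\Sigma$ of genus at least two. In the instanton case, excision identifies $H(Y)$ with $\Is(Y)$, compatibly with cobordisms \cite{KM2,KM3}.

Suppose $b_1(W)=0$, and let $A\in H_2(W;\Q)$. By \cite[Theorem 1.16]{BS5} and its proof, the instanton map with $e^{\mu(A)}$ inserted is
\begin{equation}\label{eq:series}
D_W(e^A)=e^{A^2/2}\sum_k e^{k(A)}H(W;k).
\end{equation}
For monopoles, $H(W;k)$ is the sum of the maps of the spin$^c$ structures whose $c_1$ induces $k$, and we take \eqref{eq:series} as the definition of $D_W$. In both theories the components obey a composition law, a blow-up formula, and the adjunction inequality for surfaces of positive square and positive genus \cite{BS5,KM1}. Changing the instanton bundle by a closed surface changes each component only by a sign.

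For cobordisms between rational homology spheres, we also use the following facts.
\begin{enumerate}
\item[(C1)] The groups and the components are defined over $\Q$.
\item[(C2)] Normalize the $\Z/2\Z$-grading so that $H(S^3)=\C$ is even. Then $H(W;k)$ has parity $b^+(W)$, and $\chi(H(Y))=1$ for a homology sphere. The latter follows from the surgery triangle, as in \cite[Corollary 1.4]{Sca}.
\item[(C3)] $H(W;k)=0$ if and only if $H(W;-k)=0$.
\end{enumerate}
For instantons, (C3) follows from \eqref{eq:series}, since $\mu(A)$ has degree two in the relative $\Z/4\Z$-grading. For monopoles, it follows from conjugation and a diffeomorphism of $\Sigma\times S^1$ reversing both factors.

\subsection{Connected sums}\label{sec:sums}
Excision along the distinguished surfaces, followed by a 1-handle map, gives a K\"unneth isomorphism
\[H(Y_1)\otimes H(Y_2)\cong H(Y_1\#Y_2).\]
The excision cobordism is modeled on $\Sigma$ times a pair of pants. Thus, up to scalars, this isomorphism is associative and identifies the map of a split cobordism with the graded tensor product of the maps of its factors.

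It also identifies the exchange of summands with the graded flip, up to a scalar. Indeed, exchanging the legs of the pants gives this statement up to the diffeomorphism $\rho$ which carries $Y_2$ once around the circle factor. Now apply excision along vertical tori, which is natural for $\rho$. This identifies $\rho_*$ with $1\otimes\rho_*$. On $Y_2\#(\Sigma\times S^1)$, the circle action gives an isotopy from $\rho$ to the identity. Hence $\rho_*$ is a scalar.

The manifold $(Y-B^3)\times I$ gives cobordisms in both directions between $S^3$ and $Y\#{-Y}$. They satisfy the zigzag identities, and so identify $H(-Y)$ with $H(Y)^*$. Consequently, for homology spheres, evaluation, coevaluation, graded permutations and partial supertraces are all nonzero multiples of maps covered by Theorem~\ref{thm:dim}.

\section{Composites of bypass maps}\label{sec:bypass}

In this section, all sutured manifolds are balanced handlebodies of genus at least two. We write $U[g]$ for the part of a graded space $U$ in degree $g$. Our goal is the following.

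\begin{proposition}\label{prop:bypass}
Let $U\subset\SH(M,\gamma)$ be constructible from bypass maps and isotopies. Then $\dim U[g]$ is the same in both theories, for every $g$.
\end{proposition}

\subsection{Merging two bypasses}
A \emph{port} is a disk neighborhood of a bypass arc. The region $R_+$ meets its boundary in three intervals, the \emph{terminals}. Inside the port, exactly two terminals are joined by a band of $R_+$. The three choices of band are the \emph{states} of the port, and they form a bypass triple. We draw pictures so that each bypass map turns the band counterclockwise about one of its ends. The maps of disjoint ports commute up to scalars.

\begin{lemma}\label{lem:split}
Suppose exactly four sutures run along a nonseparating 1-handle, and a port on the handle meets three adjacent ones. Then the map between the other two states of the port is zero.
\end{lemma}

\begin{proof}
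Number the strands so that the port meets strands $1,2,3$. Place a second port on strands $2,3,4$, further along the handle. In Temperley--Lieb notation, the two triangles contain the maps
\[e_1e_2\to1\to e_2e_1,\qquad e_2e_3\to1\to e_3e_2.\]
By commutativity, the composite $e_1e_2\to1\to e_3e_2$ agrees with
\[e_1e_2\to e_1e_2\cdot e_3e_2\to e_3e_2.\]
The third terms for these two maps are $e_1e_2\cdot e_2e_3$, which contains a contractible circle, and $e_2e_1\cdot e_3e_2$, which has no through strands. Both vanish by (S3). Hence $e_1e_2\to1$ is injective, and exactness finishes the proof.
\end{proof}

Let $\Delta$ be a union of disjoint ports. We will modify $(M,\gamma)$ \emph{in $\Delta$}, by attaching 1-handles with feet in $\Delta$ and changing the sutures on $\Delta$ and on the handles. A \emph{local isomorphism} is a composite of bypass maps, 1-handle maps, isotopies and their inverses, supported in this region. We require each factor to be invertible in both theories, whatever is done outside the region. Local isomorphisms commute with maps supported elsewhere.

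\begin{lemma}\label{lem:merge}
Let $f$ be the composite of the outgoing maps of two disjoint ports. There is a modification in these ports, containing disjoint ports $Q$ and $R$, such that
\begin{equation}\label{eq:merge}
\psi\doteq\iota\circ j'\circ f\circ j^{-1}\circ\pi.
\end{equation}
Here $\psi$ is a map of $Q$, $\pi$ is a surjective map of $R$, $\iota$ is an injective map of $R$, and $j,j'$ are local isomorphisms.
\end{lemma}

\begin{proof}
Label the terminals so that the two given maps change the bands by $p_1q_1\to p_1r_1$ and $p_2r_2\to p_2q_2$. Attach a 1-handle with one foot in each port, so that the two disks become an annulus. Erase the bands and add a disk $O$ of $R_+$. After cutting the annulus open along a vertical arc, the picture is
\[\begin{matrix}r_2&\quad p_2\quad&q_2\\[4pt]&O&\\[4pt]r_1&p_1&q_1\end{matrix}\]
Place ports $a_1,a_2,Q,R$ in the triangles $p_1Or_1$, $p_2Oq_2$, $q_1Oq_2$, $r_1Or_2$, respectively. The rest of the annulus belongs to $R_-$. The maps of these ports are
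\begin{align*}
a_1&:\ p_1O\to p_1r_1\to Or_1\to p_1O,& Q&:\ Oq_1\to Oq_2\to q_1q_2\to Oq_1,\\
a_2&:\ p_2O\to p_2q_2\to Oq_2\to p_2O,& R&:\ r_1r_2\xrightarrow{\pi}Or_2\to Or_1\xrightarrow{\iota}r_1r_2.
\end{align*}
Call $(p_1O,p_2O)$ position $0$ of the pair $(a_1,a_2)$, and $(p_1r_1,p_2q_2)$ position $1$. Let $a$ be the composite map from position $0$ to position $1$. Let $\psi$ be the map $Oq_1\to Oq_2$, with $R$ in state $r_1r_2$. We take $\pi$ at the source of $\psi$ and $\iota$ at its target. These three symbols refer to position $0$, and $\psi_1,\pi_1,\iota_1$ denote the corresponding maps in position $1$. We make four observations.

\begin{enumerate}
\item Put $(Q,R)$ in state $(Oq_1,Or_2)$. The horizontal circle through $O$ meets the sutures twice, so our handle is a contact 1-handle. Removing it identifies $a$ with $f$. This defines $j$.
\item Put $(Q,R)$ in state $(Oq_2,Or_1)$. The third state of either $a_i$ doubles an existing band, creating a contractible suture. So here $a$ is a local isomorphism, which we call $a'$.
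\item The maps $\psi_1,\pi_1,\iota_1$ are local isomorphisms. In the third term for $\psi_1$, the disk $O$ is isolated. In the third terms for $\pi_1$ and $\iota_1$, a horizontal circle above or below $O$ misses the sutures.
\item In position $0$, Lemma~\ref{lem:split} shows that $Or_2\to Or_1$ vanishes when $Q$ is in state $Oq_1$ or $Oq_2$. So $\pi$ is surjective and $\iota$ is injective. It also shows that $Oq_1\to Oq_2$ vanishes when $R$ is in state $Or_2$. By commutativity and exactness, $\im\psi\subset\im\iota$.
\end{enumerate}

By (4), we may write $\psi=\iota h$. Suppressing the identifications in (1), we have
\[\iota_1a'h\doteq a\iota h=a\psi\doteq\psi_1a\doteq\psi_1\pi_1^{-1}f\pi.\]
This is \eqref{eq:merge}, with $j'=(\iota_1a')^{-1}\psi_1\pi_1^{-1}$.
\end{proof}

\subsection{Presented subspaces}

\begin{definition}
A subspace $U\subset\SH(M,\gamma)$, given in each theory, is \emph{presented in $\Delta$} if the following holds. After a modification in $\Delta$, a local isomorphism carries $U$ to the image or the kernel of a composite of maps of disjoint ports in the modified region. The same data must work in both theories.
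\end{definition}

\begin{lemma}\label{lem:present}
Let $U$ be presented in $\Delta$.
\begin{enumerate}
\item $U$ has the same dimension in both theories.
\item $U$ is presented in $\Delta$ both as an image and as a kernel.
\item If $P$ is a port disjoint from $\Delta$, then the image or preimage of $U$ under a map of $P$ is presented in $\Delta\cup P$.
\item If $U'$ is presented in a set $\Delta'$ disjoint from $\Delta$, then $U\cap U'$ and $U+U'$ are presented in $\Delta\cup\Delta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be the composite in the presentation. Merge its first two ports, then merge the resulting port $Q$ with the third, and so on. Each new local isomorphism commutes with the maps of the earlier ports $R$. We obtain \eqref{eq:merge} for $f$, where $\pi$ and $\iota$ are now composites of maps of the ports $R$.

The rank of $f$ equals that of $\psi$. By exactness, the latter is determined by the dimensions of three sutured handlebody groups. So (1) follows from Theorem~\ref{thm:input}. If $\psi^-$ and $\psi^+$ precede and follow $\psi$ in its triangle, then
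\[j(\ker f)=\im(\pi\psi^-),\qquad j'(\im f)=\ker(\psi^+\iota).\]
This proves (2). For (3), use an image presentation to take images, and a kernel presentation to take preimages.

For (4), perform both modifications, so that $U=\im b$ and $U'=\ker c$. Then
\[U\cap U'=b(\ker cb),\qquad U+U'=c^{-1}(\im cb).\]
A parallel copy of a bypass arc gives a disjoint port with the same maps, up to isotopy. We can therefore present $\ker cb$ away from the ports of $b$, and $\im cb$ away from the ports of $c$. Now apply (3).
\end{proof}

It remains to deal with ports which overlap.

\begin{lemma}\label{lem:cross}
Let $A$ and $B$ each be a system of disjoint ports for $\gamma$. There are sutures $\gamma_0,\gamma_1$ and mutually disjoint systems of ports $A',B',X$ with the following properties. The pair $(\gamma_0,A')$ is isotopic to $(\gamma,A)$, and $(\gamma_1,B')$ is isotopic to $(\gamma,B)$. Moreover, $\gamma_1$ is obtained from $\gamma_0$ by trivial bypasses, or their reverses, in the ports of $X$.
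\end{lemma}

\begin{proof}
Put the bypass arcs in general position. The middle intersection of each arc with $\gamma$ divides it into two half-arcs, each lying in one of $R_\pm$. Push a finger along each half-arc, from its endpoint almost to the middle point. This shrinks each port to a small disk around the middle point. These small disks form $A'$ and $B'$.

The fingers of $A$ and $B$ would collide where two half-arcs cross. At each crossing, stop both incoming fingers just short of it. Put a small disk at the crossing, and attach both outgoing fingers to this disk. Then insert a port whose terminals are the disk and the two incoming tips. (These terminals may lie in $R_-$, which makes no difference.) These ports form $X$.

Let $\gamma_0$ join every small disk to its incoming $A$-finger. The $A$-fingers are then complete, while the pieces of the $B$-fingers can be retracted into them or into $\gamma$. So $(\gamma_0,A')$ is isotopic to $(\gamma,A)$. Define $\gamma_1$ in the same way using $B$.

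Switch the ports of $X$ one at a time, in order along each half-arc of $B$, starting from its endpoint. At every stage the fingers form a forest rooted on $\gamma$. Indeed, a switched disk is connected to $\gamma$ along $B$, and an unswitched disk is connected along $A$ to $\gamma$ or to a switched disk. Each switch therefore changes only the point of attachment of a subtree, which is a disk. This is a trivial bypass or the reverse of one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bypass}]
We first show, by induction on the recipe, that every constructible subspace is presented. The zero subspace and the whole group are the kernel and image of a trivial bypass map. Isotopies carry presentations to presentations.

Suppose $U$ is presented in $A$. Let $B$ be either a port whose map we wish to apply, or a system presenting a second subspace. Apply Lemma~\ref{lem:cross}. On $\gamma_0$, the subspace $U$ is presented in $A'$. By (S1) and Lemma~\ref{lem:present}(3), on $\gamma_1$ it is presented in $A'\cup X$. This set is disjoint from $B'$, so parts (3) and (4) of that lemma complete the induction. By part (1), total dimensions agree.

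All constructible subspaces are homogeneous. To compare graded dimensions, we induct on the number of intersections of $\gamma$ with the disk system. If each disk meets $\gamma$ at most twice, there is only one degree. Otherwise, choose a bypass arc parallel to the boundary of a disk with at least four intersections. This gives maps
\[\SH(M,\gamma')\xrightarrow{\ b\ }\SH(M,\gamma)\xrightarrow{\ c\ }\SH(M,\gamma''),\]
where $\gamma'$ and $\gamma''$ have fewer intersections after isotopy. By exactness,
\[\dim U[g]=\dim c(U)[g]+\dim b^{-1}(U)[g]-\dim b^{-1}(0)[g].\]
The terms on the right agree in the two theories, by induction and (S4).
\end{proof}

\section{From bypass maps to cobordism maps}\label{sec:cob}

\subsection{Twisted sutures}
Let $(P,\gamma)$ be a sutured handlebody. Let $s_1,\dots,s_m\subset\partial P$ be disjoint curves, each meeting $\gamma$ twice, which are linearly independent in $H_1(P)$. Declare each to be positive or negative. For even $N>0$, twist $\gamma$ a total of $N$ times along each positive curve and $-N$ times along each negative curve. Call the resulting group $V$. We identify its degrees with those of $\SH(P,\gamma)$ by giving each composite $x_iy_i$ degree zero.

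Choose $\phi_i\in H^1(P)$ with $\phi_i(s_j)=q_i\delta_{ij}$ and $q_i>0$. A \emph{box} is the set of degrees on which each $\phi_i$ takes one of $q_i$ prescribed consecutive values. It contains one representative of each coset of $\langle s_1,\dots,s_m\rangle$.

\begin{lemma}\label{lem:window}
Fix a bound on the $|\phi_i(g)|$, and let $N$ be sufficiently large. For degrees $g$ within this bound, there are injections $\theta_g:V[g]\to\SH(P[s_1,\dots,s_m])$ with the following properties.
\begin{enumerate}
\item The map $u_i=y_i^{-1}x_i$ is an isomorphism $V[g]\to V[g+s_i]$, and $\theta_{g+s_i}u_i\doteq\theta_g$.
\item The target is the direct sum of the images of the $\theta_g$, for $g$ in a box.
\item Suppose $H_1(P)/\langle s_1,\dots,s_m\rangle$ is torsion-free. Then $\theta_g$ is an isomorphism onto a single graded piece. Up to scalars, it is independent of the $\phi_i$ and commutes with bypass maps disjoint from the $s_i$.
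\end{enumerate}
\end{lemma}

\begin{proof}
First consider one curve, in the setting of (S5); compare \cite[Section 3]{LY1}. For large $|n|$, the map $u=y^{-1}x$ is an isomorphism in the middle range of degrees. Let $w$ be the dimension of a window of $q$ consecutive $\phi$-degrees in this range. Using $x$ on one half of $V_n$ and $y$ on the other gives
\[\dim V_{n+1}-\dim V_n=\begin{cases}w&n\gg0,\\-w&n\ll0.\end{cases}\]

For $n\gg0$, the map $\alpha$ into $V_n$ factors through both $x^n$ and $y^n$ on $V_0$. These have images in disjoint sets of degrees, so $\alpha=0$. Hence $\beta$ is onto and $\dim\SH(M[s])=w$. Increase $n$ further and use $\beta xy\doteq\beta$ to see that $\beta$ is onto from the middle range. Since $\beta u\doteq\beta$, it is onto from each window, and so is an isomorphism there.

For $n\ll0$, the map $\beta$ factors through both $x^{|n|}$ and $y^{|n|}$ into $V_0$. These are supported on disjoint sets of degrees, so $\beta=0$. Hence $\alpha$ is injective and again $\dim\SH(M[s])=w$. Decrease $n$ further and use $xy\alpha\doteq\alpha$ to see that the projection of $\alpha$ to the middle range is injective. Its components are related by $u$. So its projection to each window is an isomorphism.

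For several curves, apply these isomorphisms in turn, using $\beta$ for a positive curve and the inverse of the projected $\alpha$ for a negative one. The constants in (S5) are uniform, since $\phi_i(s_j)=0$ for $i\ne j$. The maps for different curves commute and preserve each other's windows, so the order is immaterial. We get an isomorphism from the part of $V$ in a box, and define $\theta_g$ to be its restriction. Moving a window by one step replaces one $\phi_i$-degree by its image under $u_i$, and leaves the other restrictions unchanged. This proves (1) and (2).

In the situation of (3), the cosets are exactly the degrees of the target, which gives the first claim. Let $P^-$ be the result of filling only the negative curves. Then $H_1(P^-)$ is also torsion-free. Given $v\in V[g]$, there is thus a unique $z\in\SH(P^-)$, in the degree corresponding to $g$, such that $\alpha z$ has component $v$ in degree $g$. We have $\theta_g(v)=\beta z$. This description proves the remaining claims.
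\end{proof}

\subsection{Two-handle cobordisms}
Call $W:Y_0\to Y_1$ \emph{elementary} if its ends are rational homology spheres, $H_1(W)=0$, and it is the trace of surgery on a framed link $L$. Let $E$ be the complement in $Y_0$ of the ball, the link, and arcs joining each component to the ball. Then $H_1(E)\cong H^2(W)$ is torsion-free.

On the $i$th torus summand of $\partial E$, let $a_i$ and $b_i$ be the slopes which are filled to obtain $Y_0$ and $Y_1$. Put two sutures of slope $c_i=b_i\pm a_i$ on this torus, and sum one of them with the suture on the sphere. The sign is chosen in the next proof. Applying (S5) to all components gives maps
\[H(Y_0)\xrightarrow{\ \alpha\ }\SH(E)\xrightarrow{\ \beta\ }H(Y_1).\]
Let $\pi_g$ be the projection of $\SH(E)$ to degree $g$.

\begin{lemma}\label{lem:components}
There is an isomorphism $\phi\mapsto A_\phi$ from $H^1(E;\Q)$ to $H_2(W;\Q)$, independent of the theory, with the following property. For generic integral $\phi$, there is a constant $\kappa$ such that
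\[k(A_\phi)=2\phi(g)+\kappa\]
defines a bijection between the $g$ with $\beta\pi_g\alpha\ne0$ and the $k$ with $H(W;k)\ne0$. Corresponding maps agree up to a nonzero scalar.
\end{lemma}

\begin{proof}
Remove from $Y_0$ the ball and a meridian $m_i$ of each $L_i$, joined to the ball by an arc. The result is the punctured $Y_0$ with contact 1-handles attached. A closure of it has the form $Y_0\#Z$, where $Z$ is a surface bundle. Surgery on $L$ turns this sutured manifold into $E$, and induces $\alpha$. The map $\beta$ is then induced by $0$-surgery on a meridian $m_i'$ of each $m_i$.

Slide each $L_i$ over $m_i'$. This unlinks $L_i$ from $m_i$, and changes neither its framing nor its isotopy class in $Y_0$. The composite cobordism of closures is therefore the sum, along an arc, of $W$ and the trace $X$ of surgery on the curves $m_i'\subset Z$. These are nonseparating curves on a fiber. We choose the signs in $c_i$ so that their framings are $-1$ relative to the fiber. Then $X$ is a Lefschetz fibration over an annulus, and it induces the canonical isomorphism between closures of \cite{BS1}.

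We claim that for $B\in H_2(X;\Q)$, the map $D_X(e^{tB})$ between the one-dimensional extremal summands is a nonzero multiple of $e^{t^2B^2/2-\kappa t}$, for some $\kappa$. Embed $X$ in a simply connected, relatively minimal Lefschetz fibration over $S^2$ with $b^+>1$ and a section. By \cite{Tau,Siv}, its canonical class is basic in both theories. Any basic class with the same value on the fiber differs from it by a multiple of the fiber, and $B$ pairs trivially with the fiber. The claim follows from the gluing formula.

Now choose the closure so that a surface dual to $\phi$ extends to $\bar S$. In the composite cobordism, write $[\bar S]=A_\phi+B$ with $A_\phi\in H_2(W;\Q)$ and $B\in H_2(X;\Q)$. The class $A_\phi$ meets the $i$th cocore $\pm\phi(a_i)$ times. The $a_i$ form a basis of $H_1(E;\Q)$, so $\phi\mapsto A_\phi$ is an isomorphism. Since $A_\phi^2+B^2=0$, excision and \eqref{eq:series} give
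\[\beta\circ e^{t\mu(\bar S)}\circ\alpha\doteq\sum_k e^{t(k(A_\phi)-\kappa)}H(W;k),\]
with a scalar independent of $t$. For monopoles, read $\langle c_1,\bar S\rangle$ for $\mu(\bar S)$. Choose $\phi$ to separate the finitely many $g$ and $k$ which occur. Comparing the coefficients of each exponential, and absorbing the constant of (S4) into $\kappa$, proves the lemma.
\end{proof}

\begin{proposition}\label{prop:elementary}
Every subspace constructible from the components of elementary cobordisms has the same dimension in both theories.
\end{proposition}

\begin{proof}
A recipe determines a finite rooted tree. Its vertices are labeled by manifolds $Y_v$. It has one directed edge for each use of a map, labeled by $(W_e,k_e)$. Crossing an edge in either direction is an integral surgery. By general position, we may therefore realize all edges by disjoint links $L_e$ in the manifold at the root.

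Join every component to the ball, and add further loops until the complement $P$ is a handlebody of genus at least two. Use the slopes $a_i,b_i,c_i$ above for the components of each $L_e$. For an additional loop, let $b_i$ be the meridian and $c_i$ any longitude. This defines sutures $\gamma$ on $P$.

Fix a vertex $v$. For a component of $L_e$, take the negative curve $a_i$ if $v$ lies on the source side of $e$, and the positive curve $b_i$ otherwise. For an additional loop, take the positive curve $b_i$. Filling all these curves gives the punctured $Y_v$. Lemma~\ref{lem:window} provides a twisted group $V_v$ and injections
\[\theta^v_g:V_v[g]\to H(Y_v).\]
Their images decompose $H(Y_v)$ into summands indexed by cosets. Let $p^v_g:H(Y_v)\to V_v[g]$ be the projection to the summand of $g$, followed by $(\theta_g^v)^{-1}$. We choose the bounds in that lemma to include a box, and a lift of each degree occurring in each $\SH(E_e)$. These choices do not depend on $N$, which we take large enough for both theories.

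Consider an edge $e:v\to w$. Define $\Psi_e:V_v\to V_w$ by applying $(xy)^{N/2}$ for each curve $a_i$ of $L_e$, and then for each $b_i$. This is a composite of bypass maps of degree zero. The remaining curves are the same at $v$ and $w$, and filling them gives $E_e$. Fill these first. By Lemma~\ref{lem:window}(3), doing so commutes with every step of $\Psi_e$. Here we use the classes $\phi_j$ of $v$ on the first half of $\Psi_e$ and those of $w$ on the second half, so the constants in (S5) are uniform. The relations in (S5) now give
\begin{equation}\label{eq:edge}
\theta^w_g\circ\Psi_e\circ p^v_g\doteq\beta\circ\pi_{\bar g}\circ\alpha,
\end{equation}
where $\bar g$ is the degree of $\SH(E_e)$ determined by $g$.

By Proposition~\ref{prop:bypass}, the set of $\bar g$ for which \eqref{eq:edge} is nonzero is the same in both theories. If it is empty, all components of $W_e$ vanish in both. Otherwise, choose $\phi$ generic for both theories. By (C3), the values $k(A_\phi)$ in Lemma~\ref{lem:components} are symmetric about zero. This determines $\kappa$, which is therefore the same in both theories. So either $H(W_e;k_e)$ vanishes in both theories, or there is one degree $g_e$ such that, in both,
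\begin{equation}\label{eq:edge2}
H(W_e;k_e)\doteq\theta^w_{g_e}\circ\Psi_e\circ p^v_{g_e}.
\end{equation}

We now prove the following by induction on the recipe. Each subspace $U\subset H(Y_v)$ which occurs is the sum of its intersections with the summands. Moreover, each $(\theta^v_g)^{-1}(U)$ is the degree-$g$ part of a subspace constructible from bypass maps and isotopies, by a recipe common to both theories.

Sums, intersections and zero maps preserve this property. For the map \eqref{eq:edge2}, the image or preimage in degree $g_e$ is computed using $\Psi_e$. We pass to other degrees in the same coset using $y_i^{-1}x_i$ and its inverse. On every other summand, the image is zero and the preimage is everything. This completes the induction. Apply Proposition~\ref{prop:bypass} at the root and sum over a box.
\end{proof}

\subsection{Removing the other handles}

\begin{lemma}\label{lem:large}
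Let $K$ be a nullhomologous knot in a rational homology sphere $Y$. For large $n$, some component of the map induced by the trace of $(-n)$-surgery on $K$ is injective in both theories.
\end{lemma}

\begin{proof}
Write $F_{n,j}$ for the component which takes the value $j$ on a capped Seifert surface. In the triangle
\[\cdots\to H(Y)\to H(Y_{-n-1}(K))\to H(Y_{-n}(K))\to\cdots,\]
the third cobordism contains a surface of fixed genus and square $n$. For large $n$, its map vanishes by adjunction. Hence $\bigcap_j\ker F_{n_0,j}=0$ for some $n_0$. We may take $n_0$ odd, so that the instanton bundle on $Y_{-n_0}(K)$ is trivial.

The first two cobordisms compose to a blow-up of the $(-n)$-trace. As in \cite[Section 4]{ABDS}, the blow-up formula and the composition law give
\[\ker F_{n+1,j}\subset\ker F_{n,j-1}\cap\ker F_{n,j+1}.\]
Only finitely many $F_{n_0,j}$ are nonzero. So $F_{n,0}$ for even $n$, or $F_{n,1}$ for odd $n$, is injective once $n$ is large.
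\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
By Proposition~\ref{prop:elementary}, it suffices to express images and preimages under $H(W;k)$ using elementary cobordisms. Choose a handle decomposition of $W$, relative to the arc, without 0- or 4-handles. Since $H_1(W)=0$, after handle slides some of the 2-handles cancel the 1-handles algebraically. Thus $W=W_1\cup W_2$ along a homology sphere, where $W_1$ has no 3-handles, $W_2$ has no 1-handles, and both have $H_1=0$.

For each 1-handle of $W_1$, choose a knot running once over it and over no other, disjoint from the attaching circles. Regard these knots as lying in the outgoing boundary of $W_1$. By adding clasps, arrange that their linking numbers there vanish. Let $T$ be the trace of successive large negative surgeries on them. By Lemma~\ref{lem:large}, some component $t$ of its map is injective in both theories.

Both $T$ and $W_1\cup T$ are elementary, since the new handles cancel the 1-handles. If $f$ is a component for $W_1$, then $tf$ is a component for $W_1\cup T$, and
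\[f(U)=t^{-1}\bigl((tf)(U)\bigr),\qquad f^{-1}(U)=(tf)^{-1}\bigl(t(U)\bigr).\]
Apply the same construction to $W_2$ turned upside down. By duality, this gives a surjective elementary component $t'$ such that $ft'$ is elementary for every component $f$ of $W_2$. Then $f(U)=(ft')(t'^{-1}(U))$ and $f^{-1}(U)=t'((ft')^{-1}(U))$.
\end{proof}

\section{The isomorphism theorem}\label{sec:iso}

A recipe has the shape of a tree, so it cannot directly compare the two ends of a self-cobordism. Connected sums will allow us to do this.

Fix finitely many homology spheres $Y_i$, and finitely many maps $f_1,\dots,f_m$ among the groups $V_i=H(Y_i)$, of the kind in Theorem~\ref{thm:main}. By (C1), we may take them to be defined over $\Q$. Superscripts $I$ and $M$ indicate the theory.

A \emph{diagram} is a formal composite of graded tensor products of the $f_j$, identity maps and graded permutations. It evaluates, in either theory, to a map between tensor products of the $V_i$. Its \emph{weight} $d\in\Z^m$ records how often each $f_j$ is used.

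\subsection{Relations among diagrams}

\begin{lemma}\label{lem:weight}
Let $D_1,\dots,D_n$ be diagrams with the same source, target and weight, and let $\lambda_i\in\Q$. Then $\sum\lambda_iD_i$ vanishes in one theory if and only if it vanishes in the other.
\end{lemma}

\begin{proof}
We may assume $n\ge3$, by adding terms with coefficient zero. Let $V_{\mathbf a}$ and $V_{\mathbf b}$ be the common source and target. Let $T:V_{\rm in}\to V_{\rm out}$ be the tensor product of $d_j$ copies of each $f_j$. The way these copies are connected in $D_i$ is a permutation of tensor factors
\[\tau_i:V_{\mathbf a}\otimes V_{\rm out}\to V_{\mathbf b}\otimes V_{\rm in}.\]
Thus $D_i=\pm\Lambda(\tau_i)$, where
\[\Lambda(\tau)=\str_{V_{\rm out}}\bigl((1\otimes T)\circ\tau\bigr).\]
By (C2), the signs are the same in both theories, and we absorb them into the $\lambda_i$. After a fixed reordering, each $\tau_i$ is a graded permutation of a single tensor product $Z$.

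Let $V_*=H(\Sigma(2,3,7))$, which has dimension three. The identity and the flip are linearly independent in $\End(V_*\otimes V_*)$. Taking tensor products of these two maps, we find linearly independent permutations $\epsilon_1,\dots,\epsilon_n$ of some tensor power $Z'$ of $V_*$. The permutations
\[v_i=\tau_i\otimes\epsilon_i\in\End(Z\otimes Z')\]
are then linearly independent.

By Section~\ref{sec:sums}, this endomorphism space is the Floer group of a homology sphere, and each line $\langle v_i\rangle$ is the image of a cobordism map from $S^3$. Every graded permutation has supertrace one, because each cycle contributes an Euler characteristic $\chi(H(Y))=1$. Hence
\[\langle v_i-v_j\rangle=\bigl(\langle v_i\rangle+\langle v_j\rangle\bigr)\cap\ker(\str)\]
is constructible.

These lines determine a projective frame in the span of the $v_i$. By von Staudt's constructions of addition and multiplication, every line with rational coordinates is obtained from them by sums and intersections, by a recipe depending only on those coordinates. So $\langle\sum\lambda_iv_i\rangle$ is constructible by one recipe in both theories. Apply the partial supertrace over $Z'$, and then $\Lambda$. Both are multiples of cobordism maps, and the result is $\langle\sum\lambda_iD_i\rangle$. Theorem~\ref{thm:dim} completes the proof.
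\end{proof}

\begin{lemma}\label{lem:scale}
After multiplying each $f_j^M$ by a suitable $c_j\in\C^\times$, the two theories satisfy exactly the same complex linear relations among diagrams.
\end{lemma}

\begin{proof}
Let $\mathcal E$ have as basis a finite set of diagrams with a common source and target. Let $K^I,K^M\subset\mathcal E$ be the kernels of evaluation. The torus $\mathbb T=(\C^\times)^m$ acts on $\mathcal E$ through the weights. For basis diagrams $D_1,\dots,D_r$, the expression
\[D_1\wedge\dots\wedge D_r=\sum_{\nu\in S_r}\operatorname{sgn}(\nu)\,D_{\nu(1)}\otimes\dots\otimes D_{\nu(r)}\]
has a single weight. It evaluates to zero exactly when the $D_i$ evaluate to linearly dependent maps. By Lemma~\ref{lem:weight}, $K^I$ and $K^M$ therefore have the same codimension $r$.

For this $r$, the values of the wedges lie in a line. In any basis of that line, they are the Pl\"ucker coordinates of the kernel. Consider a rational polynomial in these coordinates which is homogeneous in both degree and weight. Replacing products by tensor products turns it into a combination of diagrams of one weight. So it vanishes at $K^I$ if and only if it vanishes at $K^M$.

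The ideal of the closure of the $\mathbb T$-orbit of a rational point is spanned by such polynomials. Thus $K^I$ and $K^M$ have the same orbit closure in the Grassmannian, and hence the same orbit.

The same argument applies to finitely many spaces $\mathcal E$ at once, in a product of Grassmannians. For each finite collection, the elements of $\mathbb T$ which work form a nonempty Zariski closed set. Since $\mathbb T$ is Noetherian, one element works for all of them.
\end{proof}

\subsection{Constructing the isomorphisms}
We use two algebraic facts. First, the Schur functor $S_\lambda$ vanishes on a super vector space of dimension $(r|s)$ exactly when $\lambda_{r+1}>s$ \cite{BR}. Second, two finite-dimensional representations $V,V'$ of a finite quiver are isomorphic if
\[\dim\Hom(X,V)=\dim\Hom(X,V')\]
for every finite-dimensional representation $X$. This is Auslander's theorem \cite{Aus,Bon}.

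\begin{proof}[Proof of Theorem~\ref{thm:main}]
Rescale as in Lemma~\ref{lem:scale}. Let $F$ be an even map between finite direct sums of the $V_i$ and their parity shifts, whose entries are linear combinations of identities and the $f_j$. The composite of $F^{\otimes n}$ with a Young symmetrizer of shape $\lambda$ has image $S_\lambda(\im F)$. Its entries are linear combinations of diagrams, so it vanishes in both theories or in neither. By the first fact, $\im F$ has the same graded dimension in both theories. Taking $F$ to be an identity shows that the source does too. Hence so does $\ker F$.

Regard $V=(V_i,f_j)$ as a representation of the quiver with two vertices for each $i$, one for each parity. For any representation $X$, the space $\Hom(X,V)$ is the even part of the kernel of a map $F$ as above. Namely, $F$ sends $(h_i:X_i\to V_i)$ to the collection of differences $f_jh_{i}-h_{i'}f_j^X$, where $f_j:V_i\to V_{i'}$. By Auslander's theorem, $V^I\cong V^M$. This proves the theorem for our finite collection.

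Up to diffeomorphism there are countably many homology spheres and countably many pairs $(W,k)$. Exhaust them by increasing finite collections. Let $\mathcal I_n$ be the set of families $(\Phi_Y)$, each taken up to a scalar, which work for the $n$th collection. It is nonempty, and it is a torsor under a linear algebraic group.

For $n'\ge n$, the images of $\mathcal I_{n'}$ in $\mathcal I_n$ form a decreasing sequence of cosets of closed subgroups. This sequence stabilizes. The stable images surject onto one another, so the inverse limit of the $\mathcal I_n$ is nonempty. Any element of it gives the required isomorphisms.
\end{proof}

\section{Applications}\label{sec:app}

\begin{proof}[Proof of Corollaries~\ref{cor:rank} and~\ref{cor:mcg}]
The first is immediate from Theorem~\ref{thm:main}. For the second, apply the theorem to the mapping cylinders of all diffeomorphisms of $Y$ which fix the ball. The single map $\Phi_Y$ intertwines all of their actions up to scalars.
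\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nil}]
We may assume that $k$ is characteristic, since otherwise the map is zero. Suppose that
\[d=\tfrac14\bigl(k^2-2\chi(W)-3\sigma(W)\bigr)\ne0.\]
Compute $\Ms(Y)$ from $Y\#(\Sigma\times S^1)$, where $\Sigma$ has genus $h$. The group lies in one spin$^c$ structure, whose Chern class has divisibility $2h-2$. It is therefore relatively graded by $\Z/(2h-2)\Z$, and $\Ms(W;k)$ has degree $d$ \cite{KM1}.

Let $n=\dim\Ms(Y)$, and choose $h$ with $2h-2>n|d|$. A homogeneous vector and its first $n$ images lie in $n+1$ distinct degrees, so one of them is zero. Hence $\Ms(W;k)$ is nilpotent. By Corollary~\ref{cor:rank}, so is $\Is(W;k)$.
\end{proof}

\end{document}
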